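\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbb M}
\newcommand{\N}{\mathcal N}
\newcommand{\St}{\mathcal S}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\title[Realization of Principal Configurations]{Realization of Principal Configurations on Surfaces Embedded in $\mathbb R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every pair of transversal smooth foliations on the sphere, with an arbitrary closed singular set, is shown to be equivalent to the configuration of lines of curvature and umbilic points of a smooth ovaloid. The same holds for embedded surfaces of any genus when the singular set is finite.
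\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

An oriented surface immersed in $\R^3$ carries two foliations by lines of curvature, which are singular at the umbilic points. Together they form its {\it principal configuration}. Monge \cite{Mo} found this configuration for the ellipsoid, and Darboux \cite{Da} found the three patterns it has at a generic umbilic.

Gutierrez and Sotomayor \cite{GS1,GS2} began the global qualitative theory. They gave conditions for structural stability, and examples of isolated closed lines and of recurrent lines. The umbilics of codimension one were described in \cite{GGS}, and those of codimension two by Garcia and Sotomayor in \cite{GaS1}.

Behind this growing list of patterns lies the question of which pairs of foliations are principal configurations at all. The two fundamental forms are tied by the equations of Gauss and Codazzi, and these were long expected to impose restrictions. The best known ones were conjectured by Loewner (an isolated umbilic has index at most one) and by Carath\'eodory (an ovaloid has at least two umbilics). The latter holds for analytic surfaces, by work going back to Hamburger \cite{Hb}. In 2026 Alp\"oge, crediting J.-P. Smith, announced smooth counterexamples to both conjectures; Ando and Umehara \cite{AU} describe them and give a simpler construction. These examples prescribe the index of an umbilic, but not the lines around it.

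Other partial answers concern the homotopy class of the principal directions on surfaces with boundary \cite{GK}, a local problem for one field of principal directions \cite{RZ}, a single closed line \cite{GMS}, and examples of tori with dense lines \cite{GaS2}.

This paper answers the question for smooth surfaces. On the sphere there is no restriction of any kind:

\smallskip
{\it Any two transversal smooth foliations on the complement of any closed set $K\subset\mathbb S^2$ are carried onto the principal foliations of a smooth ovaloid by a homeomorphism which maps $K$ onto the umbilic set and is a diffeomorphism outside $K$.}
\smallskip

The ovaloid can be taken $C^\infty$ close to the round sphere. For finite $K$ the same is true in every genus, with a surface $C^1$ close to any given one (Theorem \ref{th:main}). Thus the phase portrait of every smooth vector field on the sphere is a principal foliation, and every local pattern occurs at an isolated umbilic. Every pair of transversal foliations of the torus is exactly the principal configuration of an embedding. A version with prescribed germs at the umbilics (Theorem \ref{th:rel}) shows that all abstract configurations satisfying the stability conditions of Gutierrez and Sotomayor occur on analytic surfaces (Theorem \ref{th:an}).

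Section \ref{sec:2} contains the definitions and the quoted results. In Section \ref{sec:3} small changes of the two foliations are realized exactly. There the linearized equation is inverted by Gromov's method for underdetermined operators \cite[2.3.8]{Gr}, and genericity comes from an infinite codimension argument in the manner of Tougeron \cite{To}. Section \ref{sec:4} treats large changes, by means of corrugations which create no umbilics; the use of corrugations goes back to Nash \cite{Na} and Kuiper \cite{Ku}. Section \ref{sec:5} makes the construction global and uniform, and the theorems are proved in Section \ref{sec:6}. Two ideas in the last two sections are adapted from the examples of Alp\"oge, Smith, Ando and Umehara: a trigonometric function whose Hessian has no umbilics, and its exponential damping.

\section{Preliminaries on Nets and Configurations}\label{sec:2}

Throughout, $\M$ is a compact connected oriented surface without boundary, and {\it smooth} means $C^\infty$. A {\it net} is an ordered pair $\N=(\mathcal F_1,\mathcal F_2)$ of smooth transversal foliations, not necessarily orientable. A {\it configuration} $(K,\N)$ consists of a closed set $K\subset\M$ and a net on $\M\setminus K$. The principal configuration of an immersion consists of its umbilic set and its minimal and maximal principal foliations, in this order.

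An {\it equivalence} of configurations is a homeomorphism which matches the singular sets and, for $i=1,2$, the leaves of the $i$-th foliations. It is {\it regular} if it is a diffeomorphism outside the singular sets. A regular equivalence conjugates all return maps smoothly.

\subsection{Structures}\label{ssec:str}

A {\it structure} $\St=(G,B)$ on a surface with a symmetric connection $\nabla$ assigns two symmetric bilinear forms $G(x,z,p)>0$ and $B(x,z,p)$ at $x$, smoothly, to each $1$-jet $(x,z,p)$ in an open neighborhood of the zero section. For a function $w$ whose $1$-jet lies in this neighborhood put
\begin{equation}\label{eq:str}
I_w=G(x,w,dw),\qquad II_w=\nabla^2w+B(x,w,dw).
\end{equation}
An {\it umbilic} of $w$ is a point where these forms are proportional. Elsewhere $II_w$ has eigenvalues $k_1<k_2$ with respect to $I_w$, and the eigenlines define a net $\N(w)$. There are two basic examples.

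\smallskip
{\it Normal graphs.} Let $\alpha_0$ be an immersion with unit normal $\nu$. Up to a positive factor, the fundamental forms of $\alpha_0+w\nu$ have the form \eqref{eq:str}, where $G(x,0,0)$ and $B(x,0,0)$ are the fundamental forms of $\alpha_0$.

\smallskip
{\it The Hessian structure} of a metric $g$ is $G=g$, $B=0$. On the unit sphere, for small $t>0$, the map
\begin{equation}\label{eq:supp}
\alpha_t(x)=(1+tw)\,x+t\operatorname{grad} w
\end{equation}
parametrizes an ovaloid with normal $x$ and support function $1+tw$. Its differential is $(1+tw)\,\id+t\nabla^2w$, and its shape operator is minus the inverse of this. So $\alpha_t$ has the same umbilics as $w$, and its principal net is $\N(w)$.

\smallskip
A change of connection only changes $B$. Multiplying $G$ by a positive function, or adding a multiple of $G$ to $B$, changes no net. Given $w_0$, a positive function $E$ and a diffeomorphism $\psi$, the nets
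\begin{equation}\label{eq:subs}
\psi^*\N\bigl(w_0+(Ef)\circ\psi^{-1}\bigr)
\end{equation}
are the nets of the functions $f$ for another structure. The case $E=1$, $\psi=\id$ is called {\it recentering} at $w_0$.

\subsection{Boxes and Holonomy}

Let $R=[-1,1]^2$, with coordinates $(u,v)$. Its {\it coordinate net} consists of the horizontal and vertical segments. A {\it box} of a net is an embedded copy of $R$ on which it is the coordinate net.

Consider a net on $R$ equal to the coordinate net near $\partial R$. Its foliations are orientable. By the Poincar\'e--Bendixson theorem the leaves of the first go from the left side to the right side, and those of the second from the bottom to the top. This defines two compactly supported diffeomorphisms of $(-1,1)$, the {\it holonomies} of the net.

\begin{proposition}\label{prop:hol}
Two such nets have the same holonomies if and only if one is carried to the other by a diffeomorphism equal to the identity near $\partial R$.
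\end{proposition}

\begin{proof}
Let $V(x)$ be the value of $v$ at the left end of the first leaf through $x$, and $U(x)$ the value of $u$ at the bottom end of the second. The map $(U,V):R\to R$ is a local diffeomorphism which restricts to a homeomorphism of $\partial R$. Hence it is a diffeomorphism. It carries the net to the coordinate net, and near $\partial R$ it is determined by the holonomies. Composing one such map with the inverse of the other gives the required diffeomorphism. The converse is clear.
\end{proof}

A holonomy $\phi$ is produced by its {\it suspension}, the foliation with leaves $u\mapsto v+\lambda(u)(\phi(v)-v)$. Here $\lambda$ is smooth and non-decreasing, and passes from $0$ to $1$ in any chosen interval.

\subsection{Two Known Theorems}

The Nash--Moser theorem will be used in the following form.

\begin{theorem}[{\cite[III.1.1.3]{Ha}}]\label{th:nm}
Let $P$ be a smooth tame map from an open subset of a tame Fr\'echet space to a tame Fr\'echet space. If $DP$ has a smooth tame family of right inverses, then $P$ is locally surjective and has a smooth tame local right inverse near each point.
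\end{theorem}

The smooth functions on a compact manifold with boundary form a tame space, and so do those which vanish to infinite order on the boundary. Nonlinear differential operators, composition, and inversion of diffeomorphisms are smooth tame maps \cite[II.1.3, II.2.2, II.2.3]{Ha}.

An umbilic with Monge form $\frac k2(u^2+v^2)+\frac a6u^3+\frac b2uv^2+\frac c6v^3+O(4)$ is {\it Darbouxian} if $b(b-a)\ne0$ and $p(bp^2-cp+a-2b)$ has simple roots. This depends only on the linear part of the differential equation of the lines of curvature, up to coordinates and a nonzero factor. A configuration satisfies the {\it Gutierrez--Sotomayor conditions} if:
\begin{itemize}
\item[a)] $K$ is finite, and near each of its points the configuration is that of a germ of immersion at a Darbouxian umbilic;
\item[b)] all closed leaves are hyperbolic;
\item[c)] the limit set of each leaf consists of singular points and closed leaves;
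\item[d)] there are no connections or loops of separatrices.
\end{itemize}
The next theorem is due to Gutierrez and Sotomayor \cite{GS1} for immersions, and to Gu\'{\i}\~nez \cite{Gu} for abstract pairs of foliations, written as positive quadratic differential forms. It is needed only for Theorem \ref{th:an}.

\begin{theorem}\label{th:gs}
A configuration satisfying {\rm a)--d)} keeps these properties and its equivalence class under $C^\infty$ small changes of the net in a given compact subset of $\M\setminus K$. If it is the principal configuration of an immersion, the same holds under $C^3$ small changes of the immersion.
\end{theorem}

\section{Small Deformations of Principal Nets}\label{sec:3}

\subsection{The Linearized Equation}

Fix a structure on an open set of the plane and a function $w$ without umbilics. Let $X_i=(\cos\theta_i,\sin\theta_i)$, $i=1,2$, span the lines of $\N(w)$. Vary $w$ in the direction $\dot w$, and pull the net back by the flow of a vector field $Y$. The functions $\eta_i=\det(X_i,Y)$ determine $Y$, and the angles vary by
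\begin{equation}\label{eq:L}
\dot\theta_i=H_i\dot w-X_i\eta_i+(\dv X_i)\,\eta_i,\qquad i=1,2.
\end{equation}
The last two terms equal $\det(X_i,[Y,X_i])$. Differentiating the eigenvector equation gives
$$(\dot{II}-k_1\dot I)(X_1,X_2)+(k_2-k_1)\,I(\dot X_1,X_2)=0,$$
and similarly for $X_2$. Hence $H_i$ is a multiple of $X_1X_2$ plus an operator of order one.

Let $L(\dot w,\eta_1,\eta_2)=(\dot\theta_1,\dot\theta_2)$. Its formal adjoint is
$$L^*(p_1,p_2)=(\mathcal E,\,T_1p_1,\,T_2p_2),\qquad \mathcal E=H_1^*p_1+H_2^*p_2,\quad T_i=X_i+2\dv X_i.$$
Write $\equiv$ for equality modulo differential operators applied to $T_1p_1$ and $T_2p_2$. Commuting $X_1$ to the right shows that each derivative of $p_1$ of order at most $n$ is $\equiv$ to a combination of the $X_2^jp_1$, $j\le n$. The same holds with the indices exchanged. By the form of $H_i$, $\mathcal E$ is $\equiv$ to an expression of order one. Therefore
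\begin{equation}\label{eq:A}
(\partial^\gamma\mathcal E)_{|\gamma|\le5}\equiv\mathbf A\cdot(X_2^jp_1,\,X_1^jp_2)_{0\le j\le6}
\end{equation}
for a $21\times14$ matrix $\mathbf A$. At each point, $\mathbf A$ represents the map which takes the $6$-jet of a solution of $T_1p_1=T_2p_2=0$ to the $5$-jet of $\mathcal E$. Put
$$\Delta=\det(\mathbf A^{t}\mathbf A),$$
the sum of the squares of the maximal minors. The functions $X_i^j\Delta$ are polynomials in the derivatives of $w$ of order $\geq3$, with coefficients depending smoothly on the $2$-jet.

Call $w$ {\it free} at $x$ if $x$ is not an umbilic and $\Delta$ does not vanish to infinite order along either leaf through $x$. That is, for each $i$ some $X_i^j\Delta(x)$, $j\ge0$, is nonzero. This condition is open in the point, the function and the structure.

A change of coordinates or a substitution \eqref{eq:subs} multiplies the arguments and the components of $L$ by nonvanishing functions. It thus multiplies $\mathbf A$ on both sides by invertible matrices, and changes $\Delta$ by a factor locally bounded away from $0$ and $\infty$. So freeness is invariant under all the operations of Subsection \ref{ssec:str}.

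\subsection{Density of Free Functions}

\begin{proposition}\label{prop:free}
Let $w$ have no umbilics on a compact set $Q$. There are arbitrarily $C^\infty$ small functions $f$, supported in any given neighborhood of $Q$, such that $w+f$ is free on $Q$.
\end{proposition}

\begin{proof}
{\it Step 1: an example.} In the Euclidean Hessian structure take $w=\frac12v^2+\varepsilon h$, and write $\Box=\partial_u^2-\partial_v^2$. From $\tan2\theta_i=2w_{uv}/\Box w$ we get, modulo $\varepsilon^2$,
$$X_1=\partial_u-\varepsilon h_{uv}\partial_v,\qquad X_2=\partial_v+\varepsilon h_{uv}\partial_u,$$
$$H_1=H_2=-(1+\varepsilon\Box h)\,\partial_u\partial_v-\varepsilon h_{uv}\Box .$$
For any $V(v)$ and $U(u)$, the equations $T_ip_i=0$ are solved modulo $\varepsilon^2$ by
$$p_1=V+\varepsilon(h_vV'+2h_{vv}V),\qquad p_2=U-\varepsilon(h_uU'+2h_{uu}U).$$
Substitution gives $\mathcal E=-\varepsilon\mathcal E_1+O(\varepsilon^2)$, where
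$$\mathcal E_1=h_{uuu}V'+2h_{uuuv}V-h_{vvv}U'-2h_{uvvv}U.$$
Thus $\mathbf A=-\varepsilon\mathbf A_1+O(\varepsilon^2)$, where $\mathbf A_1$ takes the $6$-jets of $V$ and $U$ to the $5$-jet of $\mathcal E_1$. For
$$h_0=\tfrac16(u^3+v^3)+\tfrac1{120}(u^6v^2+u^2v^6)$$
we have
$$\mathcal E_1=(1+u^3v^2)V'+4u^3vV-(1+u^2v^3)U'-4uv^3U.$$
Let $U,V$ be polynomials of degree at most $6$ for which the $5$-jet of $\mathcal E_1$ at $0$ vanishes. Restriction to the axes gives $U=U_0+cu$ and $V=V_0+cv$. Then
$$\mathcal E_1=5c\,(u^3v^2-u^2v^3)+4V_0u^3v-4U_0uv^3,$$
so $U=V=0$. Hence $\mathbf A_1$ is injective at the origin.

\smallskip
{\it Step 2: every non-umbilic $r$-jet, $r\geq2$, has a free extension.} Choose a polynomial $h$ with zero $r$-jet at $0$, whose $9$-jets at $(1,0)$ and $(0,1)$ are translates of that of $h_0$ at $0$. For small $\varepsilon\ne0$ the function $\frac12v^2+\varepsilon h$ has no umbilics in the disc of radius $2$. By Step 1, $\Delta\ne0$ on neighborhoods of $(1,0)$ and $(0,1)$ which do not depend on $\varepsilon$. The two leaves through $0$ are close to the axes, so they meet these neighborhoods. The leaves and $\Delta$ are analytic. Therefore $\frac12v^2+\varepsilon h$ is free at $0$. Fix such an $\varepsilon$.

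Now let $w$ be non-umbilic at $0$ for an arbitrary structure. Choose linear coordinates in which $I_w(0)=du^2+dv^2$ and $II_w(0)=k_1du^2+k_2dv^2$. In the coordinate $x/\delta$, the functions
$$w(x)+(k_2-k_1)\,\delta^2f(x/\delta)$$
define a structure for the unknown $f$. As $\delta\to0$ it converges in $C^\infty$ on compact sets to a structure in which the net of $f$ is the Hessian net of $\frac12v^2+f$. By openness, the choice $f=\varepsilon h$ is free at $0$ for small $\delta$. It does not change the $r$-jet of $w$.

\smallskip
{\it Step 3: transversality.} Fix $i$, and let $z$ be a non-umbilic infinite jet at which all the $X_i^j\Delta$ vanish. Let $r\geq2$, and keep the $r$-jet equal to that of $z$. By Step 2, some $X_i^j\Delta$ is then a nonzero polynomial in the variables of order $>r$. So it has a partial derivative in these variables, possibly of order zero, which vanishes at $z$ and has nonzero differential there in these variables.

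Apply this with $r=2$, then with $r$ equal to the order of the function just found, and then once more in the same way. We obtain three functions on a finite jet space which vanish at $z$ and have independent differentials there. They belong to a countable list which does not depend on $z$.

Consequently a function without umbilics is free wherever its jets avoid a certain countable family of submanifolds of codimension $3$. By Thom's transversality theorem, a dense set of functions of two variables avoids them all. Multiplying the perturbation by a cutoff function ends the proof.
\end{proof}

\subsection{Exact Solution for Nearby Nets}

\begin{proposition}\label{prop:small}
Let $D$ be a smooth closed disc in the plane. Let $0$ be free on $D$ for a structure $\St_0$, with net $\N_0$. Consider the pairs $(\St,\N)$ of a structure and a net, defined on a fixed neighborhood of $D$, such that $\N=\N_{\St}(0)$ outside $D$. For all such pairs $C^\infty$ close to $(\St_0,\N_0)$, there are a function $f$ and a diffeomorphism $\chi$, both supported in $D$, with
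$$\chi^*\N_{\St}(f)=\N.$$
They depend continuously on the pair. They can be taken in any prescribed $C^\infty$ neighborhood of $(0,\id)$ if the pair is close enough.
\end{proposition}

\begin{proof}
We first construct a differential operator which is a right inverse of $L$. Let $\mathcal I$ be the set of expressions obtained by applying differential operators to $L^*(p_1,p_2)$. Multiply \eqref{eq:A} by $\mathbf A^t$ and by the adjugate of $\mathbf A^t\mathbf A$. This shows that $\Delta p_i\in\mathcal I$. Since
$$T_i(qp_i)=(X_iq)\,p_i+q\,T_ip_i$$
for every function $q$, induction gives $(X_i^j\Delta)p_i\in\mathcal I$ for all $j$. By compactness there is $n$ with $\sum_{j\le n}(X_i^j\Delta)^2>0$ on $D$. Hence $p_i\in\mathcal I$.

So $L^*$ has a differential left inverse, whose adjoint $J$ satisfies $LJ=\id$. The same formulas apply to all nearby structures and functions $f$. The coefficients of $J$ are smooth functions of finitely many derivatives of $f$, and of $G$ and $B$ along the $1$-jet of $f$.

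Let $C_0^\infty(D)$ be the space of smooth functions on the plane supported in $D$. Restrict the structures to a compact domain with smooth boundary in the space of $1$-jets, containing the zero section over $D$ in its interior. For small $f\in C^\infty_0(D)$ and $Z\in C_0^\infty(D)^2$, put $\chi=\id+Z$ and
$$P(\St,f,Z)=\bigl(\St,\ \theta[\chi^*\N_\St(f)]-\theta[\N_\St(0)]\bigr),$$
where $\theta[\,\cdot\,]$ is the pair of angles of a net. This map is smooth tame, and its second component lies in $C_0^\infty(D)^2$.

The derivative of that component in $(f,Z)$ is given by \eqref{eq:L} at $f$, with $Y=\dot Z\circ\chi^{-1}$, followed by composition with $\chi$ and multiplication by nonvanishing functions. As $J$ preserves supports, it provides a smooth tame family of right inverses of this derivative. Since $DP$ is triangular, $DP$ has such a family too. Apply Theorem \ref{th:nm}, after restricting $(f,Z)$ to the prescribed neighborhood.
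\end{proof}

\section{Large Deformations of Principal Nets}\label{sec:4}

\subsection{Corrugations without Umbilics}

A corrugation whose crests are almost parallel to one foliation shears the other by an arbitrary amount, and hardly affects the holonomy of the first.

\begin{proposition}\label{prop:wave}
Suppose that $\N(w)$ is the coordinate net of $R$. Let $a$ be a smooth function supported in the interior of $R$, and let $\tau=\sigma a^2$, with $\sigma=\pm1$. There are functions $f_n$, supported in $\supp a$ and tending to $0$ in $C^1$, such that $w+f_n$ has no umbilics and the holonomies of $\N(w+f_n)$ converge in $C^\infty$ to those of the net
$$dv=-\tau\,du,\qquad du=0.$$
The same holds with the roles of the two foliations exchanged.
\end{proposition}

\begin{proof}
Write $I_w=g_1du^2+g_2dv^2$ and $II_w=k_1g_1du^2+k_2g_2dv^2$. Only $k_1\ne k_2$ will be used, which accounts for the last assertion. Fix a constant $\beta\ne0$ of sign $\sigma$, and put $s=u+\beta v$. A direction transversal to the lines $s=\mathrm{const}$ is spanned by $(1-\beta m,m)$, where $m=dv/ds$. It is an eigenline of $II_w+t\,ds^2$ with respect to $I_w$ if and only if
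\begin{equation}\label{eq:m}
m\,(m-1/\beta)+T\,(m-P)=0,
\end{equation}
where
$$T=\frac{(\beta^2g_1+g_2)\,t}{\beta g_1g_2(k_2-k_1)},\qquad P=\frac{\beta g_1}{\beta^2g_1+g_2}.$$
Both $P$ and $Q=1/\beta-P$ have sign $\sigma$. If
\begin{equation}\label{eq:T}
T=P(\rho-1)-Q(\rho^{-1}-1),\qquad\rho>0,
\end{equation}
then the roots of \eqref{eq:m} are
$$m_1=-P(\rho-1),\qquad m_2=1/\beta+Q(\rho^{-1}-1).$$
They are distinct, since $m_2-m_1=P\rho+Q/\rho$.

Let $\rho$ depend on an angle $\vartheta$ by
$$\rho=(1+\tau/P)(1+e\cos\vartheta),\qquad 1-e^2=(1+\tau/P)^{-2}(1+\tau/Q)^{-2}.$$
Since $\tau/P=a^2/|P|$ and $\tau/Q=a^2/|Q|$, we can take $e$ equal to $a$ times a positive smooth function. So $\rho$ is smooth and positive, and $\rho=1$ where $a=0$. The means in $\vartheta$ are $\langle\rho\rangle=1+\tau/P$ and $\langle\rho^{-1}\rangle=1+\tau/Q$. With $t(x,\vartheta)$ defined by \eqref{eq:T}, it follows that
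\begin{equation}\label{eq:mean}
\langle t\rangle=0,\qquad\langle m_1\rangle=-\tau,\qquad\langle m_2\rangle=1/\beta+\tau.
\end{equation}

Let $\Phi(x,\vartheta)$ be the periodic solution of $\Phi_{\vartheta\vartheta}=t$ with mean zero, and put
$$f_\delta(x)=\delta^2\,\Phi(x,s/\delta).$$
This function is supported in $\supp a$ and tends to $0$ in $C^1$ with $\delta$. The forms \eqref{eq:str} of $w+f_\delta$ are smooth functions of $(x,\vartheta,\delta)$, evaluated at $\vartheta=s/\delta$. At $\delta=0$ these functions equal $I_w$ and $II_w+t\,ds^2$. Hence for small $\delta$ there are no umbilics, and the two foliations are given by
$$\frac{dv}{ds}=m_i(s,v,s/\delta,\delta),\qquad i=1,2,$$
where $m_i$ is smooth, periodic in its third argument, and equal for $\delta=0$ to the root found above.

Extend the net to the plane by horizontal and vertical lines. Up to fixed affine changes of variable and possibly inversion, the holonomies are the flow maps of these equations over a bounded interval of $s$. By the first order averaging theorem \cite[Ch.~2]{SVM}, the flow maps converge uniformly, as $\delta\to0$, to those of $dv/ds=\langle m_i\rangle$. The variational equations of all orders have the same periodic form, so the convergence is in $C^\infty$.

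By \eqref{eq:mean}, the averaged foliations are spanned in the coordinates $(u,v)$ by
$$(1+\beta\tau,\,-\tau)\qquad\text{and}\qquad(-\beta^2\tau,\,1+\beta\tau).$$
As $\beta\to0$ these fields converge in $C^\infty$ to $(1,-\tau)$ and $(0,1)$. Choose $\beta_n\to0$, and then $\delta_n$ small enough.
\end{proof}

\subsection{Arbitrary Nets on a Disc}

\begin{proposition}\label{prop:disc}
Let $w$ be free on an open disc, and let $\N$ be any net on the disc which equals $\N(w)$ outside a compact set. There are a function $f$, arbitrarily small in $C^1$, and a diffeomorphism $\chi$, both with compact support, such that $w+f$ is free and $\chi^*\N(w+f)=\N$.
\end{proposition}

\begin{proof}
{\it Step 1: reduction to a box.} An {\it elementary move} changes only one foliation of a net, and only on a compact subset of the interior of one of its boxes. We claim that finitely many such moves lead from $\N(w)$ to $\N$.

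Describe the two nets by pairs of real angle functions $\theta$ and $\theta'$, which agree outside a compact set $Q$ and satisfy $\theta_1<\theta_2<\theta_1+\pi$. These inequalities are convex, so $\theta^t=(1-t)\theta+t\theta'$ is a net for $0\le t\le1$. By compactness there is $r>0$ with the following property: for every net close to one of the $\theta^t$, each ball of radius $r$ centered in $Q$ lies in the interior of a box. Take a finite partition of unity $\lambda_j$ on $Q$, subordinate to such balls, and a large integer $n$. Pass from $\theta^{k/n}$ to $\theta^{(k+1)/n}$ by adding the functions $\lambda_j(\theta_i'-\theta_i)/n$ one at a time. This proves the claim.

Diffeomorphisms take elementary moves to elementary moves, and the conclusion of the proposition includes freeness. So it suffices to treat a single move. We may assume that $\N(w)$ is the coordinate net of $R$, and that $\N$ differs from it only in the horizontal foliation, on a compact subset of $R_0=(-b,b)^2$, $b<1$. The holonomies of $\N$ are $(\phi,\id)$, with $\phi$ supported in $(-b,b)$.

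\smallskip
{\it Step 2: approximation of the holonomies.} Take a non-negative vector field supported in $(-b,b)$ and positive on an interval containing $\supp\phi$. Its flow $\phi_+$ at a large time satisfies $\phi_+\geq\id$ and $\phi_+\geq\phi$. Thus $\phi=\phi_-\circ\phi_+$ with $\phi_-\le\id$.

Suspend $\phi_+$ in the left half of $R_0$ and $\phi_-$ in the right half. The slope of each suspension has constant sign. A non-negative compactly supported function $q$ is the $C^\infty$ limit of the squares $\xi^2(q+\varepsilon)$, where $\xi$ is a cutoff function equal to $1$ on $\supp q$. So Proposition \ref{prop:wave} applies in each half. It gives functions $f_n$, supported in $R_0$ and tending to $0$ in $C^1$, such that $w+f_n$ has no umbilics and its holonomies $(\phi_n,\phi_n')$ tend to $(\phi,\id)$ in $C^\infty$. By Proposition \ref{prop:free} and openness, we may also assume that $w+f_n$ is free. The maps $\phi_n$ and $\phi_n'$ are supported in $[-b,b]$.

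\smallskip
{\it Step 3: correction of the error.} Fix $b<b'<b''<1$. Choose disjoint closed discs $D_1$, $D_2$ in the interior of $R$, disjoint from $\overline{R_0}$, whose interiors contain $[b',b'']\times[-b,b]$ and $[-b,b]\times[b',b'']$ respectively. In the first rectangle replace the horizontal foliation of $\N(w+f_n)$ by the suspension of $\phi\circ\phi_n^{-1}$. In the second replace the vertical foliation by the suspension of $(\phi_n')^{-1}$. The resulting net $\N_n$ has holonomies exactly $(\phi,\id)$.

Near $D_1\cup D_2$ the function $w+f_n$ is the fixed free function $w$, and there $\N_n\to\N(w)$ in $C^\infty$. For large $n$, Proposition \ref{prop:small} gives a small function $f'$ and a diffeomorphism $\chi'$, supported in $D_1\cup D_2$, such that $w+f_n+f'$ is free and
$$\chi'^*\N(w+f_n+f')=\N_n.$$
By Proposition \ref{prop:hol}, $\N_n$ and $\N$ differ by a diffeomorphism supported in the interior of $R$.
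\end{proof}

\section{Nets on Surfaces of Bounded Geometry}\label{sec:5}

In this section $(W,g)$ is an oriented surface, not necessarily connected, of {\it bounded geometry}. This means that $g$ is complete, its injectivity radius is positive, and its curvature is bounded with all derivatives.

A function or a line field is {\it bounded} if, in normal coordinates on balls of a fixed radius, its derivatives of each order $\geq0$ are bounded independently of the center. The same word is used for nets, diffeomorphisms and structures, with the following additions. The angle of a bounded net stays away from $0$ and $\pi$. The inverse of a bounded diffeomorphism is bounded. A bounded structure is defined for $|z|+|p|\le c$, for some $c>0$, and $G$ is uniformly positive. The local expressions of a bounded object form a relatively compact set in the $C^\infty$ topology.

For a bounded structure, a bounded function $w$ is {\it uniformly non-umbilic}, or {\it uniformly free}, on a set if all limits of the local expressions of $(\St,w)$ centered in that set are non-umbilic, or free, at the origin. By compactness this amounts to uniform positive lower bounds for $k_2-k_1$ and, in the second case, for some finite sums $\sum_{j\le n}|X_i^j\Delta|$, $i=1,2$. So both properties survive bounded perturbations which are small in a suitable $C^k$ norm.

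For small $r$, a maximal $r/4$-separated set $\{x_j\}$ gives uniformly bounded functions $\xi_j$, supported in the balls $B(x_j,r)$, with $\sum\xi_j^2=1$. The indices can be divided into classes $c=1,\dots,n_0$, with $n_0$ independent of $r$, so that the balls $B(x_j,4r)$ of each class are disjoint.

\subsection{Functions without Umbilics}

\begin{proposition}\label{prop:seed}
Let $\St$ be a bounded structure with $G(x,0,0)=g$, and let $\ell$ be a bounded line field. There is a bounded, uniformly non-umbilic function $w$, arbitrarily small in $C^1$, whose maximal principal direction stays uniformly away from $\ell^\perp$.
\end{proposition}

\begin{proof}
Let $e_1,e_2$ be the positive orthonormal frame with $e_1+e_2\in\ell$. It is defined up to a common sign. For a symmetric form $S$ put
$$\Pi(S)=\bigl(S(e_1,e_1)-S(e_2,e_2),\ S(e_1,e_2)\bigr),\qquad\Gamma=\{0\}\times(-\infty,0].$$
Then $\Pi(S)\in\Gamma$ exactly when $S$ is a multiple of $g$ or has maximal eigenline $\ell^\perp$. So the ray $\Gamma$ is what must be avoided.

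Fix a small $r$. On each ball $B(x_j,r)$ of class $c$ choose functions $\varphi_j$, $\tilde\varphi_j$, uniformly bounded with all derivatives, such that
$$d\varphi_j(e_2)=0,\qquad d\tilde\varphi_j(e_1)=0,\qquad 4^c\le|d\varphi_j|,\,|d\tilde\varphi_j|\le2\cdot4^c.$$
For a large parameter $N$ put
$$F=\sum\xi_j\cos N\varphi_j,\qquad\tilde F=\sum\xi_j\cos N\tilde\varphi_j,$$
$$\kappa=F\tilde F+(F^2-\tfrac12)(\tilde F^2-\tfrac12).$$
All constants below are independent of $N$. Where $F=\tilde F$ we have $\kappa=F^4+\frac14$. Since $|F|,|\tilde F|\le n_0$, there is $\eta>0$ such that
\begin{equation}\label{eq:kappa}
|F-\tilde F|\le2\eta\quad\Longrightarrow\quad\kappa\geq\tfrac18.
\end{equation}

The function
$$f_1=-N^{-2}\sum\xi_j\bigl(|d\varphi_j|^{-2}\cos N\varphi_j+|d\tilde\varphi_j|^{-2}\cos N\tilde\varphi_j\bigr)$$
satisfies $\Pi(\nabla^2f_1)=(F-\tilde F,0)+O(1/N)$. Next,
$$F^2-\tfrac12=\tfrac12\sum_j\xi_j^2\cos2N\varphi_j+\sum_{j<k}\sum_\pm\xi_j\xi_k\cos N(\varphi_j\pm\varphi_k),$$
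and likewise for $\tilde F$. Overlapping balls have different classes, so all these phases have differentials of norm at least $1$. Therefore $\kappa$ is a uniformly locally finite sum of terms $q\cos N\varphi\cos N\tilde\varphi$, with $d\varphi(e_2)=d\tilde\varphi(e_1)=0$ and $|d\varphi|,|d\tilde\varphi|\geq1$. Let $f_2$ be the sum of the corresponding terms
$$\frac{q\,\sin N\varphi\,\sin N\tilde\varphi}{N^2\,d\varphi(e_1)\,d\tilde\varphi(e_2)}.$$
Then $\nabla^2f_2=O(1)$ and $\nabla^2f_2(e_1,e_2)=\kappa+O(1/N)$.

Fix $\varepsilon>0$ so small that the first component of $\Pi(\varepsilon\nabla^2f_2)$ is at most $\eta$ in absolute value. By \eqref{eq:kappa},
$$\Pi\bigl(\nabla^2(f_1+\varepsilon f_2)\bigr)=y+O(1/N),$$
where $y$ takes values in a fixed compact subset $\mathcal Y$ of $\{|y_1|\geq\eta\}\cup\{y_2\geq\varepsilon/8\}$. This set is disjoint from $\Gamma$. Since $\Gamma$ is a cone, we can fix $\Lambda>0$ so that $\Pi(B(x,0,0))+\Lambda\mathcal Y$ is at distance at least $1$ from $\Gamma$ for all $x$.

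Put $w=\Lambda(f_1+\varepsilon f_2)$. Its $C^1$ norm is $O(1/N)$. Hence $I_w=g+O(1/N)$, $II_w=O(1)$, and
$$\Pi(II_w)=\Pi(B(x,0,0))+\Lambda y+O(1/N).$$
Any large fixed $N$ gives the conclusion.
\end{proof}

\begin{remark}\label{rm:cut}
The construction can be cut off. Let $\zeta:W\to[0,1]$ be smooth with compact support. Suppose that on $\supp\zeta\cap\overline{\{\zeta<1\}}$ the function $0$ is non-umbilic, with maximal direction $\ell$. Then $\zeta w$ satisfies the conclusion on $\supp\zeta$. Indeed, on that compact intersection the main term of $\Pi(II_{\zeta w})$ is $(0,q)+\Lambda\zeta y$ with $q>0$, and these points lie in a fixed compact set disjoint from $\Gamma$. Only finitely many balls are used, so no boundedness hypothesis is needed.
\end{remark}

\subsection{Realization with Uniform Bounds}

\begin{proposition}\label{prop:glob}
Let $\St$ be a bounded structure with $G(x,0,0)=g$. Let $\N$ be a net on $W$ whose second line field $\ell$ is bounded, and let $\varepsilon>0$. There are a function $w$ without umbilics, with $\|w\|_{C^1}<\varepsilon$, and a diffeomorphism $\psi$ moving points by less than $\varepsilon$, such that $\psi^*\N(w)=\N$. If $\N$ is bounded, then $w$ can be taken bounded.
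\end{proposition}

\begin{proof}
Take $r$ small, with $4rn_0<\varepsilon$. Write $B_r$ for the ball of radius $r$ in normal coordinates. Let $w_0$ be given by Proposition \ref{prop:seed}.

\smallskip
{\it Step 1: making $w_0$ uniformly free.} We treat the classes in turn. Consider the local expressions of $(\St,w_0)$ on $\overline{B}_{3r}$ at the centers of one class. Their closure is compact and consists of data without umbilics. For each element of the closure, Proposition \ref{prop:free} gives a small perturbation, supported in $B_{2r}$, which makes it free on $\overline B_r$. The same perturbation works on a closed neighborhood of that element, so finitely many perturbations suffice. They define a bounded perturbation of $w_0$ which is uniformly free on the balls $B(x_j,r)$ of this class. If they are small enough, they preserve the conclusions of Proposition \ref{prop:seed} and those already obtained for earlier classes.

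\smallskip
{\it Step 2: changing the net.} Measure angles from $\ell$. Each of $\N(w_0)$ and $\N$ is described by a global pair of functions with $|\theta_2|<\pi/2$ and $\theta_2-\pi<\theta_1<\theta_2$. Call these pairs $\theta^0$ and $\theta$. Let $\N^c$ be the net with angles
$$\theta^0+\Bigl(\sum_{\mathrm{class}(j)\le c}\xi_j^2\Bigr)(\theta-\theta^0),\qquad 0\le c\le n_0.$$
Starting from $\psi_0=\id$, we construct free functions $w_c$ and diffeomorphisms $\psi_c$ with $\psi_c^*\N(w_c)=\N^c$.

Let $\St'$ be the structure in which $f$ has the net $\psi_{c-1}^*\N(w_{c-1}+f\circ\psi_{c-1}^{-1})$. For this structure $0$ is free and has the net $\N^{c-1}$. That net differs from $\N^c$ only in the balls $B(x_j,r)$ of class $c$. Apply Proposition \ref{prop:disc} in each of the disjoint balls $B(x_j,2r)$. This gives $f$ and $\chi$ with $\chi^*\N_{\St'}(f)=\N^c$. Put
$$w_c=w_{c-1}+f\circ\psi_{c-1}^{-1},\qquad\psi_c=\psi_{c-1}\circ\chi.$$
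The difference $w_c-w_{c-1}$ can be made as small in $C^1$ as we wish, and $\chi$ moves points by at most $4r$. So $w_{n_0}$ and $\psi_{n_0}$ prove the first assertion.

\smallskip
{\it Step 3: uniform bounds.} Suppose that $\N$ is bounded, so that all the $\N^c$ are. Assume inductively that $w_{c-1}$ and $\psi_{c-1}$ are bounded and that $w_{c-1}$ is uniformly free. Then $\St'$ is bounded. The local expressions of $(\St',\N^c)$ on $\overline B_{3r}$, at the centers of class $c$, have compact closure $\mathcal D$. For each element of $\mathcal D$ the function $0$ is free, and its net agrees with the prescribed one outside $\overline B_r$.

Fix $d\in\mathcal D$, and let $(f_d,\chi_d)$ be a solution for $d$ given by Proposition \ref{prop:disc} in $B_{2r}$. Let $(\St'',\N'')\in\mathcal D$ be close to $d$. The nets $(\chi_d)_*\N''$ and $\N_{\St''}(f_d)$ are close, and they agree outside $\overline B_{2r}$. After recentering at $f_d$, Proposition \ref{prop:small} corrects $(f_d,\chi_d)$ to a free solution for $(\St'',\N'')$. This solution is still small in $C^1$, and it depends continuously on the data in a closed neighborhood of $d$.

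Finitely many such neighborhoods cover $\mathcal D$. So the solutions in Step 2 can be chosen in such a way that the triples (data, $f$, $\chi$) lie in a compact set of triples with $f$ free. Then $w_c$ and $\psi_c$ are bounded and $w_c$ is uniformly free, which completes the induction.
\end{proof}

\section{The Realization Theorems}\label{sec:6}

\begin{theorem}\label{th:main}
Let $(K,\N)$ be a configuration on $\M$, and let $\alpha_0:\M\to\R^3$ be a smooth immersion. Suppose that $K$ is finite, or that $\alpha_0$ is totally umbilic on a neighborhood of $K$.

Then there are a smooth immersion $\alpha$, arbitrarily $C^1$ close to $\alpha_0$, and a regular equivalence $\psi$ from $(K,\N)$ to the principal configuration of $\alpha$. The map $\psi$ fixes the points of $K$ and is arbitrarily $C^0$ close to the identity. If $\alpha_0$ is an embedding, so is $\alpha$.

If $\alpha_0$ is the inclusion of the unit sphere, then $K$ may be any closed set, and $\alpha$ can be taken arbitrarily $C^\infty$ close to $\alpha_0$. In particular it is an ovaloid.
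\end{theorem}

\begin{proof}
If $K$ is finite, cut off the Monge function of $\alpha_0$ near each point of $K$. This $C^1$ small change makes $\alpha_0$ planar there. So we may assume that $\alpha_0$ is totally umbilic near $K$. Let $g_0$ be the induced metric and $W=\M\setminus K$. If $K$ is empty, apply Proposition \ref{prop:glob} to the structure of normal graphs. From now on $K\ne\emptyset$.

\smallskip
{\it Step 1: a metric adapted to a line field $\ell$ on $W$.} Choose a continuous function $m\geq\max(1,1/\dist(\cdot,K))$ on $W$ such that, for each $k\geq1$, $|\nabla^k\ell|\le m^k$ outside a compact subset of $W$. There is a smooth function $\mu\geq m$ with
\begin{equation}\label{eq:mu}
|\nabla^k\mu|\le C_k\,\mu^{k+1},\qquad k\geq1.
\end{equation}
To obtain it, embed $\M$ in $\R^3$, extend $1/m$ by zero on $K$, and let $\Sigma\subset\R^4$ be its graph. The regularized distance $\delta$ to $\Sigma$ is smooth outside $\Sigma$, is comparable to the distance, and satisfies $|\partial^\gamma\delta|\le C_\gamma\delta^{1-|\gamma|}$; see \cite[Ch.~VI, Theorem 2]{St}. Take $\mu(x)=C/\delta(x,0)$ with $C$ large.

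Put $g=\mu^4g_0$. For $x_0\in W$ let $\lambda=\mu(x_0)^2$. Take $g_0$-normal coordinates $x$ centered at $x_0$, and use $y=\lambda x$ on a small fixed ball. These charts lie in $W$. By \eqref{eq:mu}, in them $g$ is uniformly positive, and $g$, $\ell$ and $\mu-\mu(x_0)$ are uniformly bounded with all derivatives. Hence $g$ has bounded geometry and $\ell$ is bounded.

Since $g$ is complete and $\mu\to\infty$ at $K$, the $g_0$-diameter of a $g$-ball of fixed radius tends to zero as its center tends to $K$. So a diffeomorphism of $W$ which moves points by less than $\varepsilon$ in $g$ extends, by the identity on $K$, to a homeomorphism of $\M$. As $g\geq g_0$, the extension is $\varepsilon$-close to the identity.

\smallskip
{\it Step 2: reduction to an orthogonal net.} The angle of $\N$ may tend to zero at $K$. To remove this difficulty, apply Step 1 to the second line field of $\N$. Then apply the first assertion of Proposition \ref{prop:glob} to the Hessian structure of $g$. The nets of this structure are orthogonal. So a regular equivalence close to the identity carries $\N$ to an orthogonal net, and we may assume that $\N$ itself is orthogonal. Now choose $\mu$ and $g$ anew, for this net. Then $\N$ is bounded.

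\smallskip
{\it Step 3: damping.} Take the structure of normal graphs over $\alpha_0$. Subtract from $B$ the product of $G$ and the mean curvature of $\alpha_0$, so that $B(x,0,0)=0$ near $K$. Substitute
$$w=e^{-\mu}f,$$
multiply $I_w$ by $\mu^4$, and multiply $II_w$ by $e^\mu$. This gives a structure on $W$ for the unknown $f$, whose first form at $f=0$ is $g$.

This structure is bounded. In the chart at $x_0$ put $E=e^{-\mu(x_0)}$, and include the Christoffel terms in $B$. For the unknown $w/E=e^{\mu(x_0)-\mu}f$, the coefficients are, up to uniformly controlled positive factors,
$$G(y/\lambda,\,Ez,\,E\lambda p)\qquad\text{and}\qquad E^{-1}\lambda^{-2}B(y/\lambda,\,Ez,\,E\lambda p).$$
They are uniformly bounded with all derivatives, because $\lambda\geq1$, $E\lambda\le1$, and $B(x,0,0)$ has compact support in $W$. The factor $e^{\mu(x_0)-\mu}$ and its inverse are bounded by Step 1.

Proposition \ref{prop:glob} now gives a bounded, $C^1$ small function $f$ and a diffeomorphism $\psi$ of $W$, such that $w=e^{-\mu}f$ has no umbilics in $W$ and $\psi^*\N(w)=\N$. In the metric $g_0$ the function $w$ is $C^1$ small, and
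$$|\nabla^kw|\le C_k'\,\mu^{2k}e^{-\mu}.$$
Since $\mu\geq1/\dist(\cdot,K)$, the extension of $w$ by zero is smooth on $\M$ and vanishes to infinite order on $K$. Therefore $\alpha=\alpha_0+w\nu$ is smooth and its umbilic set is exactly $K$. By Step 1, $\psi$ extends to the required equivalence.

For the unit sphere, use in Step 3 the Hessian structure of $g_0$ in place of the normal graphs. Then take the ovaloid \eqref{eq:supp}, with $t$ small.
\end{proof}

\begin{remark}
The following are special cases.
\begin{itemize}
\item[i)] The orbits of any smooth vector field on $\mathbb S^2$ form, up to a regular equivalence, a principal foliation of a smooth ovaloid. Take for $K$ the set of zeros, and for $\mathcal F_2$ the orthogonal foliation.
\item[ii)] Any net on a punctured open disc $D\setminus\{p\}$ occurs at an isolated umbilic. Take $K=\{p\}\cup(\mathbb S^2\setminus D)$.
\item[iii)] There is a smooth ovaloid with a single umbilic whose lines of curvature form a global coordinate grid. Take the coordinate net of $\R^2=\mathbb S^2\setminus\{\infty\}$.
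\item[iv)] Any net on the torus is equal to the principal net of an embedding without umbilics, in any isotopy class. Here $K=\emptyset$, and the embedding is $\alpha\circ\psi$.
\end{itemize}
\end{remark}

In Theorem \ref{th:main} the surface has contact of infinite order with a sphere or a plane at each umbilic. The next result allows the germs at the umbilics to be prescribed instead, for instance as in \cite{Da,GGS,GaS1}. An immersion is called free where the function $0$ is free for its normal graphs.

\begin{theorem}\label{th:rel}
Let $(K,\N)$ agree with the principal configuration of an immersion $\alpha_0$ on an open set $V\supset K$. Let $C\subset V$ be a compact neighborhood of $K$.

If $\alpha_0$ is free on $\partial C$, then there is a smooth immersion $\alpha$, arbitrarily $C^1$ close to $\alpha_0$ and equal to it on $C$, whose principal configuration is the image of $(K,\N)$ by a diffeomorphism of $\M$ equal to the identity on $C$.

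Freeness on $\partial C$ can always be achieved by an arbitrarily $C^\infty$ small change of $\alpha_0$ and $\N$ near $\partial C$.
\end{theorem}

\begin{proof}
For the last assertion, perturb $\alpha_0$ by Proposition \ref{prop:free} and replace $\N$ on $V\setminus K$ by the new principal net.

Let $\zeta:\M\to[0,1]$ vanish near $C$ and equal $1$ near $\M\setminus V$. Let $\ell$ be the second line field of $\N$. Remark \ref{rm:cut} gives a $C^1$ small function $w_0$ which vanishes near $C$, has no umbilics outside $K$, and whose maximal direction is nowhere orthogonal to $\ell$. It is free near $\partial C$. By Proposition \ref{prop:free} and openness, a small perturbation supported away from $C$ makes it free on all of $\M\setminus C$.

The nets $\N(w_0)$ and $\N$ agree near $C$. So Step 2 in the proof of Proposition \ref{prop:glob} can be carried out with finitely many small balls disjoint from $C$. This proves the theorem. The argument applies to any structure on $\M$.
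\end{proof}

\begin{theorem}\label{th:an}
Every configuration on $\M$ satisfying the Gutierrez--Sotomayor conditions is equivalent to the principal configuration of a real analytic embedded surface which satisfies the same conditions. If $\M=\mathbb S^2$, the surface can be taken to be an ovaloid.
\end{theorem}

\begin{proof}
Start from any embedding. At each $p\in K$, move the germ given by condition a) rigidly so that it is tangent to the embedding with the same normal, and insert it by a cutoff function. An orientation preserving germ of diffeomorphism extends to a diffeomorphism supported in a small disc. So, after moving the configuration by a diffeomorphism, it agrees near $K$ with the principal configuration of the new embedding. Theorem \ref{th:rel} and the first part of Theorem \ref{th:gs} give a smooth embedding whose principal configuration is equivalent to the given one and satisfies a)--d). Approximate it in $C^3$ by an analytic embedding, and use the second part of Theorem \ref{th:gs}.

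Let now $\M=\mathbb S^2$. An orientation preserving M\"obius transformation preserves the order of the principal foliations, and multiplies their differential equation by a nonzero factor. So we may assume that the germ at $p$ has normal $p$ and the same curvature there as the unit sphere. It is then parametrized by its normal, with a support function $1+w_p$. Choose $w$ on $\mathbb S^2$ equal to $w_p$ near each $p$. Argue as above with the Hessian structure of the sphere, recentered at $w$, and apply \eqref{eq:supp} to the resulting function. The parameter $t$ changes the equation of the lines of curvature only by a nonzero factor, so the umbilics remain Darbouxian. Analytic approximation preserves strict convexity.
\end{proof}

\begin{remark}
In Theorem \ref{th:main} the equivalence cannot in general be a diffeomorphism at $K$, since principal foliations are orthogonal and the angle of $\N$ may tend to zero there. The surface cannot in general be analytic, by \cite{Hb}. In positive genus some hypothesis on $K$ is necessary, since a connected open set of umbilics lies in a sphere or a plane. Which unstable configurations occur on analytic surfaces is not decided here.
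\end{remark}

\end{document}
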